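\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cores}{\mathrm{cor}}
\newcommand{\GK}{\mathcal{G}}

\title{The regular inverse Galois problem:\\ the case of metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite metabelian group is the Galois group of a regular extension of $k(T)$, for every field $k$ and in particular for $k=\Q$. This covers all nilpotent groups of class $3$ and all groups of order $64$ or $p^5$. The same holds for every extension of a metacyclic group by an abelian group. We obtain these results by constructing regular Galois extensions of rational function fields for which all embedding problems with abelian kernel of a given exponent are solvable.

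\textbf{Keywords:} regular inverse Galois problem, metabelian groups, embedding problems, flasque tori.

\textbf{Classification (MSC 2020):} 12F12, 12G05.
\end{abstract}

\section{Introduction}

Let $k$ be a field and $G$ a finite group. The inverse Galois problem asks whether
\begin{equation}\label{IG}
G\cong\Gal(L/k)\quad\text{for some Galois extension } L/k. \tag{IG}
\end{equation}
Its geometric form, which goes back to Hilbert, asks whether
\begin{equation}\label{RIG}
G\cong\Gal(L/k(T))\quad\text{for some Galois extension } L/k(T) \text{ with } L\cap\bar k=k. \tag{RIG}
\end{equation}
When \eqref{RIG} holds, $G$ is said to be \emph{regular over $k$}. It is then a Galois group over every Hilbertian field containing $k$. Every finite group is conjectured to be regular over every field. This is known over large fields, such as $\Q_p$, by work of Harbater and Pop (cf.~\cite{Pop}), and the main case is $k=\Q$. We refer to \cite{SerreTopics}, \cite{MM} and \cite{Debes} for surveys.

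For solvable groups there is a wide gap between the two problems. Shafarevich proved \eqref{IG} for all solvable groups over number fields (cf.~\cite[IX.6]{NSW}). One can even prescribe the local behaviour of the extension, up to the Brauer--Manin obstruction, by results of Harpaz and Wittenberg in the supersolvable case \cite{HW} and of Demeio in general \cite{Demeio}. These proofs choose auxiliary primes of the number field, and they do not produce regular extensions.

What is known about \eqref{RIG} for solvable groups over $\Q$ comes mainly from wreath products, which solve \emph{split} embedding problems with abelian kernel. This method is due to Saltman \cite{Saltman}, Thompson and Matzat (cf.~\cite[IV.2]{MM}). It realizes the \emph{semiabelian} groups, that is, those obtained from the trivial group by taking split extensions with abelian kernel and quotients. Nilpotent groups of class $2$ are semiabelian, and so are solvable groups with abelian Sylow subgroups. However, Dentzer \cite{Dentzer} showed that some groups of order $2^6$ and $3^5$ are not. Those groups are metabelian, meaning that their commutator subgroup is abelian. To our knowledge, \eqref{RIG} over $\Q$ has remained open for metabelian groups, and even for nilpotent groups of class $3$.\\

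In this article we settle the metabelian case, together with a family of groups of derived length $3$.

\begin{thm}[Consequence of Theorem \ref{main}]\label{intro}
Let $k$ be any field and let $G$ be a finite group with an abelian normal subgroup $N$. Suppose that $G/N$ is abelian, or more generally a quotient of a direct product of metacyclic groups. Then $G$ is regular over $k$.
\end{thm}

Here a group is metacyclic if it has a cyclic normal subgroup with cyclic quotient. The theorem applies to all nilpotent groups of class at most $3$, and to all groups of order $2^6$ or $p^5$ with $p$ prime, since these are metabelian (cf.~\cite[III.7 and III.11]{Huppert}). It does not reach arbitrary $p$-groups; see the remark at the end of the text.

The difficulty lies in non-split embedding problems. Over a rational function field $K$, their obstructions lie in groups $H^2(K,N)$, and no general way is known to kill such a class while keeping the field rational. We therefore build the extension with group $Q=G/N$ so that all obstructions vanish. This amounts to lifting the tautological cocycle $\sigma\mapsto\sigma-1$, with values in the augmentation ideal of $Q$, to a free module. We do it by adding one cyclic subgroup $\langle t\rangle$ at a time. The lift already constructed is described by finitely many Kummer classes. We choose the next cyclic extension, of larger degree than is needed, so that these classes are norms from it. The extra degree then allows us to ``divide a cocycle by $t-1$'', and this gives the next lift.

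Several ingredients are classical. The translation of group extensions into modules over the augmentation ideal belongs to the theory of relation modules (cf.~\cite{Gruenberg}). The cyclic extensions come from the wreath product construction. The absence of roots of unity in $k$ is dealt with by the flasque resolutions of Colliot-Th\'el\`ene and Sansuc \cite{CTS77,CTS87}. Let us also mention that Kummer theory and corestriction underlie Merkurjev and Scavia's description of the classes in $H^2(Q,N)$ that vanish for \emph{every} $Q$-extension of a field with enough roots of unity \cite{MS}. We have to kill the other classes as well.\\

Section \ref{sec prel} recalls standard facts on regular realizations and embedding problems, and introduces the notion of a Kummer lift. In Section \ref{sec cyclo} we show that cyclotomic extensions of prime fields have Kummer lifts, which starts the induction. Section \ref{sec divide} contains the inductive step. The main theorem is stated and proved in Section \ref{sec main}.

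\section{Preliminaries}\label{sec prel}

For a field $K$, we write $K^s$ for a separable closure and $\GK_K=\Gal(K^s/K)$. Homomorphisms and cocycles on $\GK_K$ are continuous, ``cocycle'' means $1$-cocycle, and modules are left modules. An extension $K'/K$ is \emph{rational} if it is finitely generated and purely transcendental. In that case there is an exact sequence
\[1\to\GK_{K'K^s}\to\GK_{K'}\to\GK_K\to 1,\]
and we use it to regard modules, homomorphisms and cocycles for $\GK_K$ as objects for $\GK_{K'}$.

\subsection{Regular realizations}

Let $K/k$ be a rational extension and $G$ a finite group. A homomorphism $\rho:\GK_K\to G$ is \emph{$k$-regular} if $\rho(\GK_{Kk^s})=G$. We use the following standard facts, valid over any field (cf.~\cite[\S\S16.2--16.4]{FJ} and \cite[IV.2]{MM}).

\begin{pro}\label{standard}
Let $k$ be a field and $G$ a finite group.
\begin{itemize}
\item[(i)] The group $G$ is regular over $k$ if and only if there are a rational extension $K/k$ and a $k$-regular homomorphism $\GK_K\to G$.
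\item[(ii)] If $G$ is abelian, it is regular over $k$.
\item[(iii)] If $G=NH$, where $N$ is an abelian normal subgroup and $H$ is a subgroup that is regular over $k$, then $G$ is regular over $k$.
\end{itemize}
\end{pro}

Assertion (iii) is the wreath product construction, since $G$ is a quotient of $N\rtimes H$ and hence of $N\wr H$.

\subsection{Embedding problems and cocycles}

Fix a prime power $q$ and put $R=\Z/q$. For a finite group $\Gamma$, let $I_\Gamma\subset R[\Gamma]$ be the augmentation ideal. A homomorphism $\rho:\GK_K\to\Gamma$ turns every $\Gamma$-module into a $\GK_K$-module and defines the \emph{tautological cocycle}
\[c_\rho:\GK_K\to I_\Gamma,\qquad \sigma\mapsto\rho(\sigma)-1.\]

\begin{lem}\label{free}
Suppose that $c_\rho=f\circ z$, where $z$ is a cocycle with values in a free $R[\Gamma]$-module $P$ and $f:P\to I_\Gamma$ is $\Gamma$-linear. Then $\rho^*:H^2(\Gamma,N)\to H^2(K,N)$ is zero for every finite $R[\Gamma]$-module $N$.
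\end{lem}

\begin{proof}
Let $1\to N\to E\to\Gamma\to1$ be an extension. We must lift $\rho$ to $E$. Write $J_E$, $J_N$, $J_\Gamma$ for the augmentation ideals over $\Z$. There is a classical exact sequence of $\Gamma$-modules
\[0\to N\to J_E/J_NJ_E\to J_\Gamma\to0,\]
whose first map is $x\mapsto x-1$ (cf.~\cite[VI.6]{HS}). As $J_\Gamma$ is torsion-free and $qN=0$, tensoring with $R$ gives an exact sequence
\[0\to N\to D\xrightarrow{d} I_\Gamma\to0.\]
The map $e\mapsto(e-1,\bar e)$ is a homomorphism from $E$ to the group
\[E'=\{(x,\gamma)\in D\rtimes\Gamma \;:\; d(x)=\gamma-1\}.\]
It is an isomorphism, because it induces the identity on $N$ and on $\Gamma$. Since $P$ is free, $f=d\circ h$ for some $\Gamma$-linear map $h:P\to D$. Then $\sigma\mapsto(h(z_\sigma),\rho(\sigma))$ is a homomorphism $\GK_K\to E'$ lifting $\rho$.
\end{proof}

\subsection{Kummer lifts}

Assume now that $q$ is invertible in $K$. Let $\rho:\GK_K\to\Gamma$ be a \emph{surjective} homomorphism through which the action of $\GK_K$ on $\mu_q$ factors. For a subgroup $H\subset\Gamma$, let $K_H$ be the fixed field of $\rho^{-1}(H)$ and put $\Ind_H^\Gamma\mu_q=R[\Gamma]\otimes_{R[H]}\mu_q$. Shapiro's lemma and Kummer theory give
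\begin{equation}\label{shapiro}
H^1(K,\Ind_H^\Gamma\mu_q)\cong K_H^*/K_H^{*q}.
\end{equation}
For $H\subset H'$, the surjection $\Ind_H^\Gamma\mu_q\to\Ind_{H'}^\Gamma\mu_q$ given by $g\otimes\zeta\mapsto g\otimes\zeta$ induces the corestriction. Under \eqref{shapiro}, this is the norm from $K_H$ to $K_{H'}$.

\begin{defi}
A \emph{Kummer lift of $\rho$ modulo $q$} is a triple $(P,f,z)$, where
\begin{itemize}
\item $P=\bigoplus_{j=1}^s\Ind_{H_j}^\Gamma\mu_q$ for some subgroups $H_1,\dots,H_s$ of $\Gamma$;
\item $f:P\to I_\Gamma$ is $\Gamma$-linear;
\item $z:\GK_K\to P$ is a cocycle with $f\circ z=c_\rho$.
\end{itemize}
Elements $u_j\in K_{H_j}^*$ representing the components of the class of $z$ under \eqref{shapiro} are called \emph{coordinates} of the lift.
\end{defi}

\begin{rem}
The module $R[\Gamma]\cong\Ind_1^\Gamma\mu_q$ is allowed as a summand of $P$. Hence, to obtain a Kummer lift, it is enough that $f\circ z$ be cohomologous to $c_\rho$. Indeed, if $c_\rho(\sigma)-f(z_\sigma)=(\rho(\sigma)-1)b$ with $b\in I_\Gamma$, we add to $P$ a summand $R[\Gamma]$, with the map $1\mapsto b$ and the cocycle $\sigma\mapsto\rho(\sigma)-1$.
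\end{rem}

\section{Flasque tori and cyclotomic extensions}\label{sec cyclo}

In this section $k$ is a prime field, $q$ is a power of a prime $p$ invertible in $k$, and $\Delta=\Gal(k(\mu_q)/k)$. A $k$-torus $S$ split by $k(\mu_q)$ is \emph{flasque} if its character module $\hat S$ satisfies $\hat H^{-1}(H,\hat S)=0$ for all subgroups $H\subset\Delta$. The following lemma is a special case of the computations of \cite{CTS77} over global fields.

\begin{lem}\label{flasque}
If $S$ is a flasque $k$-torus split by $k(\mu_q)$, then $H^1(k,S)=0$.
\end{lem}

\begin{proof}
For finite $k$ this is Lang's theorem. Let $k=\Q$ and let $\Delta_v\subset\Delta$ be the decomposition group of a place $v$. Write $(-)^\vee$ for the Pontryagin dual. Tate--Nakayama duality (cf.~\cite[\S6.3]{PR}) gives an exact sequence
\[0\to A^\vee\to H^1(\Q,S)\to\bigoplus_vH^1(\Delta_v,\hat S)^\vee\to H^1(\Delta,\hat S)^\vee,\]
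where $A$ is the kernel of $H^2(\Delta,\hat S)\to\prod_vH^2(\Delta_v,\hat S)$ and the last arrow is dual to the restriction maps.

The prime $p$ is totally ramified in $\Q(\mu_q)$, so $\Delta_p=\Delta$ and $A=0$. For $v\neq p$ the group $\Delta_v$ is cyclic, so $H^1(\Delta_v,\hat S)\cong\hat H^{-1}(\Delta_v,\hat S)=0$. The direct sum is thus reduced to its term $v=p$, and the last arrow is an isomorphism. Hence $H^1(\Q,S)=0$.
\end{proof}

\begin{pro}\label{base}
The natural surjection $\GK_k\to\Delta$ has a Kummer lift modulo $q$.
\end{pro}

\begin{proof}
View $I_\Delta$ as a finite $k$-group of multiplicative type. Its character module $\mathrm{Hom}(I_\Delta,\mu_q)$ is a $\Delta$-module. By \cite[Prop.~1.3]{CTS87}, there is an exact sequence
\[1\to I_\Delta\to S\xrightarrow{h}U\to1,\]
where $S$ and $U$ are tori split by $k(\mu_q)$, with $S$ flasque and $U$ quasi-trivial. Thus $U$ is a product of Weil restrictions of $\mathbb{G}_m$ from subfields of $k(\mu_q)$, and $P:=U[q]$ is a sum of modules $\Ind_H^\Delta\mu_q$.

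Since $q$ kills $I_\Delta$, multiplication by $q$ on $S$ factors as $g\circ h$ with $g:U\to S$. As $h$ is surjective, $h\circ g$ is multiplication by $q$ on $U$. So $g$ restricts to a map $f:P\to I_\Delta$, and it defines a morphism from the Kummer sequence
\[1\to P\to U\xrightarrow{q}U\to1\]
to the previous sequence which is the identity on the right-hand terms. The connecting map $U(k)\to H^1(k,I_\Delta)$ therefore factors through
\[f_*:H^1(k,P)\to H^1(k,I_\Delta).\]
This connecting map is surjective by Lemma \ref{flasque}, so $f_*$ is surjective. In particular, its image contains the class of the tautological cocycle.
\end{proof}

\section{``Dividing a cocycle by $t-1$''}\label{sec divide}

We now pass from a group $\Gamma$ to a semidirect product $C\rtimes\Gamma$ with $C$ cyclic. We first construct the field extension, and then the Kummer lift.

\subsection{Cyclic extensions with prescribed norms}

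\begin{lem}\label{norms}
Let $K$ be a field and let $\tilde C$ be a finite cyclic group with an action of $\GK_K$. Let $E_1,\dots,E_s\subset K^s$ be finite extensions of $K$ such that each $\GK_{E_j}$ acts trivially on $\tilde C$. Let $u_j\in E_j^*$ be elements having a $|\tilde C|$-th root in $K^s$. Then there are a rational extension $K'/K$ and a cocycle $\psi:\GK_{K'}\to\tilde C$ such that:
\begin{itemize}
\item[(i)] $\psi(\GK_{K'K^s})=\tilde C$;
\item[(ii)] each $u_j$ is a norm from the cyclic extension of $E_jK'$ cut out by the homomorphism $\psi|_{\GK_{E_jK'}}$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a finite Galois extension $F/K$ such that $\GK_F$ acts trivially on $\tilde C$ and $F$ contains the fields $E_j$ and a $|\tilde C|$-th root of each $u_j$. Let $e_1,\dots,e_d$ be a basis of $F/K$. Put
\[K'=K(x_1,\dots,x_d),\qquad F'=FK',\qquad x=\textstyle\sum_ie_ix_i\in F'.\]
The $d$ conjugates $g(x)$, for $g\in\Gal(F/K)=\Gal(F'/K')$, are independent linear forms in the $x_i$.

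By Proposition \ref{standard}(ii), there is an $F$-regular homomorphism $\GK_{F(x)}\to\tilde C$. Let $\chi\in H^1(F',\tilde C)$ be its restriction, and let $\psi$ be a cocycle representing $\cores_{F'/K'}(\chi)$.

The restriction of $\psi$ to $\GK_{F'}$ is $\sum_g g\chi$, and $g\chi$ comes from an $F$-regular homomorphism $\GK_{F(g(x))}\to\tilde C$. A product of geometrically integral curves is geometrically integral, so $(g\chi)_g$ maps $\GK_{K'K^s}$ onto $\tilde C^d$. This proves (i).

For (ii), embed $\tilde C$ in $\Q/\Z$. For a character $\theta$ of the absolute Galois group of a field and a non-zero element $u$ of that field, let $(\theta,u)$ be the Brauer class of the associated cyclic algebra. This symbol is bilinear, and it vanishes if and only if $u$ is a norm from the extension cut out by $\theta$ (cf.~\cite[XIV.1]{SerreLF}). Since $F/K$ is Galois and contains $E_j$, the double coset formula gives
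\[\psi|_{\GK_{E_jK'}}=\cores_{F'/E_jK'}(\theta_j),\]
where $\theta_j$ is a sum of some of the $g\chi$. By the projection formula,
\[(\psi|_{\GK_{E_jK'}},u_j)=\cores_{F'/E_jK'}(\theta_j,u_j).\]
The right-hand side is zero, because $\theta_j$ is killed by $|\tilde C|$ and $u_j$ is a $|\tilde C|$-th power in $F'$.
\end{proof}

\subsection{Extending a Kummer lift}

Let $q$ be a prime power invertible in $K$, and $R=\Z/q$. Let $\rho:\GK_K\to\Gamma$ be a surjection with a Kummer lift $(P,f,z)$ modulo $q$. Write $P=\bigoplus_j\Ind_{H_j}^\Gamma\mu_q$ and let $u_j\in K_{H_j}^*$ be coordinates.

Let $\tilde C=\langle t\rangle$ be a finite cyclic group on which $\Gamma$ acts. Let $C$ be a quotient of $\tilde C$ such that $q$ divides $|\tilde C|/|C|$, and write $t$ also for the image of $t$ in $C$. Put
\[\tilde\Gamma=\tilde C\rtimes\Gamma,\qquad\Gamma'=C\rtimes\Gamma.\]
We regard $\Gamma$ as a subgroup of both.

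\begin{pro}\label{step}
Let $K'/K$ be a rational extension and $\tilde\rho:\GK_{K'}\to\tilde\Gamma$ a surjection lifting $\rho$. Assume that each $u_j$ is a norm from the fixed field of $\tilde\rho^{-1}(H_j)$ down to $K_{H_j}K'$. Then the induced surjection $\rho':\GK_{K'}\to\Gamma'$ has a Kummer lift $(P',f',z')$ modulo $q$ with
\[P'=\big(R[\Gamma']\otimes_{R[\Gamma]}P\big)\oplus R[\Gamma'],\qquad f'(g\otimes v,\,a)=g\,f(v)+a\,(t-1).\]
\end{pro}

\begin{proof}
Put $\tilde P=R[\tilde\Gamma]\otimes_{R[\Gamma]}P=\bigoplus_j\Ind_{H_j}^{\tilde\Gamma}\mu_q$. Let $\pi:R[\tilde\Gamma]\to R[\Gamma]$ be the projection, and consider the $\tilde\Gamma$-linear maps
\[\tilde f:\tilde P\to R[\tilde\Gamma],\quad g\otimes v\mapsto g\,f(v),
\qquad\quad
\pi_P:\tilde P\to P,\quad g\otimes v\mapsto\pi(g)v.\]
They satisfy $\pi\circ\tilde f=f\circ\pi_P$.

As a $\tilde\Gamma$-module, $P$ is $\bigoplus_j\Ind_{\tilde C\rtimes H_j}^{\tilde\Gamma}\mu_q$, and the fixed field of $\tilde\rho^{-1}(\tilde C\rtimes H_j)$ is $K_{H_j}K'$. Under \eqref{shapiro}, the map $H^1(K',\tilde P)\to H^1(K',P)$ induced by $\pi_P$ is thus the sum of the norm maps in the statement. By assumption, its image contains the class of $z$. Since $\pi_P$ is surjective, we can adjust by a coboundary and find a cocycle $\tilde z:\GK_{K'}\to\tilde P$ with $\pi_P\circ\tilde z=z$.

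Consider the cocycle
\begin{equation}\label{w}
w_\sigma=\tilde\rho(\sigma)-1-\tilde f(\tilde z_\sigma)\in R[\tilde\Gamma].
\end{equation}
We have $\pi(w_\sigma)=\rho(\sigma)-1-f(z_\sigma)=0$. Hence $w$ takes its values in
\[\ker\pi=R[\tilde\Gamma]\,(t-1).\]

We now divide by $t-1$. The ring $R[\tilde\Gamma]$ is a free right $R[\tilde C]$-module. So the elements $a\in R[\tilde\Gamma]$ with $a(t-1)=0$ are exactly the left multiples of $\sum_{c\in\tilde C}c$. The image of this sum in $R[\Gamma']$ is
\[\frac{|\tilde C|}{|C|}\sum_{c\in C}c=0.\]
Writing $a\mapsto\bar a$ for the projection $R[\tilde\Gamma]\to R[\Gamma']$, we obtain a well-defined $\tilde\Gamma$-linear map
\[\delta:R[\tilde\Gamma]\,(t-1)\to R[\Gamma'],\qquad a(t-1)\mapsto\bar a.\]
It satisfies $\delta(b)(t-1)=\bar b$ for all $b$.

Let $y_\sigma$ be the image of $\tilde z_\sigma$ in $R[\Gamma']\otimes_{R[\Gamma]}P$, and put $z'_\sigma=(y_\sigma,\delta(w_\sigma))$. This is a cocycle with values in $P'$. Projecting \eqref{w} to $R[\Gamma']$ gives
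\[f'(z'_\sigma)=\overline{\tilde f(\tilde z_\sigma)}+\overline{w_\sigma}=\rho'(\sigma)-1.\]
Finally, $f'$ takes its values in $I_{\Gamma'}$, and $P'\cong\bigoplus_j\Ind_{H_j}^{\Gamma'}\mu_q\oplus\Ind_1^{\Gamma'}\mu_q$ has the required form.
\end{proof}

\begin{rem}
The subgroups occurring in $P'$ are those occurring in $P$, together with the trivial subgroup. This is what will let us apply Lemma \ref{norms} repeatedly, even when $\Gamma$ acts non-trivially on $\tilde C$.
\end{rem}

\section{Statement and proof of the main theorem}\label{sec main}

The groups that can be reached by iterating Proposition \ref{step} are the following.

\begin{defi}
Let $m\geq1$ be an integer. An \emph{$m$-tower} is a sequence of finite groups
\[Q_0=1,\qquad Q_i=(\Z/n_i)\rtimes Q_{i-1}\quad(1\leq i\leq r),\]
in which each action of $Q_{i-1}$ on $\Z/n_i$ lifts to an action on $\Z/mn_i$. A finite group is \emph{$m$-admissible} if it is a quotient of the last term $Q_r$ of an $m$-tower.
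\end{defi}

\begin{thm}\label{main}
Let $k$ be a field, $m\geq 1$ an integer and $Q$ an $m$-admissible group. Then there are a rational extension $K/k$ and a $k$-regular homomorphism $\rho:\GK_K\to Q$ such that
\[\rho^*:H^2(Q,N)\to H^2(K,N)\]
is zero for every finite $Q$-module $N$ killed by $m$.

Moreover, every extension of $Q$ by a finite abelian group killed by $m$ is regular over $k$.
\end{thm}

We first give examples of admissible groups. With $m=|N|$, they show that Theorem \ref{main} implies Theorem \ref{intro}.

\begin{pro}\label{examples}
For every $m\geq1$, the following finite groups are $m$-admissible:
\begin{itemize}
\item quotients and direct products of $m$-admissible groups;
\item metacyclic groups;
\item abelian groups.
\end{itemize}
\end{pro}

\begin{proof}
The case of quotients is clear. If $(Q_i)_{i\leq r}$ and $(Q'_j)_{j\leq s}$ are $m$-towers, then so is $Q_0,\dots,Q_r,\,Q'_1\times Q_r,\dots,Q'_s\times Q_r$. This gives direct products.

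A metacyclic group is generated by two elements $a,b$ with $bab^{-1}=a^e$, where $e$ is a unit modulo the order $n_2$ of $a$. Lift $e$ to $\tilde e\in(\Z/mn_2)^*$, and let $n_1$ be a common multiple of the orders of $b$ and $\tilde e$. Put $Q_1=\Z/n_1$ and $Q_2=(\Z/n_2)\rtimes Q_1$, with the generator of $Q_1$ acting by $e$. This is an $m$-tower, and $Q_2$ maps onto $\langle a,b\rangle$. Finally, abelian groups are direct products of cyclic groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Steps 0 to 2 prove the first assertion, and Step 3 deduces the second.

\paragraph*{Step 0: We may assume that $k$ is a prime field and that $Q=Q_r$.}
Let $k_0$ be the prime field of $k$. A $k_0$-regular homomorphism on $\GK_{k_0(x_1,\dots,x_d)}$ restricts to a $k$-regular homomorphism on $\GK_{k(x_1,\dots,x_d)}$, and a class that vanishes over the first field vanishes over the second. The first assertion also passes from $Q_r$ to any quotient $Q$, because the map $H^2(Q,N)\to H^2(K,N)$ then factors through $H^2(Q_r,N)$.

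So fix an $m$-tower $Q_0,\dots,Q_r=Q$ and a prime field $k$. Let $\Sigma$ be the set of those prime powers $q>1$ that divide $m$ exactly and are invertible in $k$. For $q\in\Sigma$, put $\Delta_q=\Gal(k(\mu_q)/k)$. By Proposition \ref{base}, we can fix a Kummer lift $(P_q,f_q,z_q)$ of $\GK_k\to\Delta_q$ modulo $q$.

\paragraph*{Step 1: Construction of the extension.}
We construct rational extensions $K_i/k$ and $k$-regular homomorphisms $\rho_i:\GK_{K_i}\to Q_i$, for $0\leq i\leq r$. For $q\in\Sigma$, the homomorphism $\rho_i$ and the action on $\mu_q$ define
\[\rho_{i,q}:\GK_{K_i}\to\Gamma_{i,q}:=Q_i\times\Delta_q,\]
which is surjective because $\rho_i$ is $k$-regular. We require the following property.
\begin{itemize}
\item[$(*_i)$] For every $q\in\Sigma$, the map $\rho_{i,q}$ has a Kummer lift modulo $q$ with module
\[P_{i,q}=\Ind_{\Delta_q}^{\Gamma_{i,q}}P_q\;\oplus\;(\Z/q)[\Gamma_{i,q}]^{\oplus i},\]
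whose map to $I_{\Gamma_{i,q}}$ is $g\otimes v\mapsto g\,f_q(v)$ on the first summand.
\end{itemize}
For $i=0$ we take $K_0=k$. Suppose that $K_{i-1}$ and $\rho_{i-1}$ have been constructed. Put $\tilde C=\Z/mn_i$ and $C=\Z/n_i$, and choose an action of $Q_{i-1}$ on $\tilde C$ lifting its action on $C$. Then $\GK_{K_{i-1}}$ acts on $\tilde C$ through $\rho_{i-1}$, and $\Gamma_{i-1,q}$ acts on $\tilde C$ through its first factor.

For each $q\in\Sigma$, the module $P_{i-1,q}$ is a sum of modules $\Ind_{H}^{\Gamma_{i-1,q}}\mu_q$ with $H\subset\Delta_q$. List these summands for all $q\in\Sigma$ at once. Let $H_j$ be the subgroups that occur, $E_j$ their fixed fields, and $u_j\in E_j^*$ the corresponding coordinates. Since $\Delta_q$ acts trivially on $\tilde C$, so does each $\GK_{E_j}$.

We may assume that each $u_j$ has a $|\tilde C|$-th root in $K_{i-1}^s$. This is automatic in characteristic $0$. In characteristic $\ell>0$, we replace $u_j$ by $u_j^{\ell^a}$, with $a$ large and $\ell^a\equiv1\pmod q$, which does not change its class modulo $q$-th powers.

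Lemma \ref{norms} now provides a rational extension $K_i/K_{i-1}$ and a cocycle $\psi:\GK_{K_i}\to\tilde C$. Define
\[\tilde\rho_i:\GK_{K_i}\to\tilde C\rtimes Q_{i-1},\qquad\sigma\mapsto(\psi(\sigma),\rho_{i-1}(\sigma)).\]
The image of $\GK_{K_ik^s}$ contains $\tilde C$ by Lemma \ref{norms}(i). It maps onto $Q_{i-1}$, because $\GK_{K_ik^s}$ maps onto $\GK_{K_{i-1}k^s}$. So $\tilde\rho_i$ is $k$-regular, and so is the induced homomorphism $\rho_i:\GK_{K_i}\to C\rtimes Q_{i-1}=Q_i$.

Fix $q\in\Sigma$. Together with the action on $\mu_q$, the map $\tilde\rho_i$ gives a surjection
\[\GK_{K_i}\to(\tilde C\rtimes Q_{i-1})\times\Delta_q=\tilde C\rtimes\Gamma_{i-1,q}\]
that lifts $\rho_{i-1,q}$. For an index $j$ belonging to $q$, the preimage of $H_j$ under this surjection is the kernel of $\psi|_{\GK_{E_jK_i}}$. By Lemma \ref{norms}(ii), the element $u_j$ is a norm from the fixed field of this kernel down to $E_jK_i$. Also, $q$ divides $|\tilde C|/|C|=m$. Proposition \ref{step} therefore applies, and it gives exactly the Kummer lift required in $(*_i)$.

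\paragraph*{Step 2: Vanishing of the obstructions.}
Put $K=K_r$ and $\rho=\rho_r$. By decomposing $N$ into primary components, we may assume that it is killed by a prime power $q$ dividing $m$ exactly. If $q$ is a power of the characteristic $\ell$ of $K$, then $H^2(K,N)=0$, since $K$ has $\ell$-cohomological dimension at most $1$ (cf.~\cite[II.2.2]{SerreGC}).

Otherwise $q\in\Sigma$. Put $R=\Z/q$ and $\Gamma=Q\times\Delta_q$. The projection $R[\Gamma]\to R[Q]$ sends the tautological cocycle of $\rho_{r,q}$ to $c_\rho$. It kills $R[\Gamma]\,I_{\Delta_q}$, and hence the image of the first summand of $P_{r,q}$. By $(*_r)$, the cocycle $c_\rho$ is thus the image of a cocycle with values in $R[\Gamma]^{\oplus r}$ under a $\Gamma$-linear map $R[\Gamma]^{\oplus r}\to I_Q$. As $\Delta_q$ acts trivially on $I_Q$, this map factors through the free $R[Q]$-module $R[Q]^{\oplus r}$. Lemma \ref{free} now shows that $\rho^*:H^2(Q,N)\to H^2(K,N)$ is zero.

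\paragraph*{Step 3: Regularity of the extensions of $Q$.}
Let $k$ and $Q$ be as in the statement again, with $K$ and $\rho$ given by the first assertion. Let $1\to N\to G\to Q\to1$ be an extension with $N$ finite abelian and killed by $m$. Choose a subgroup $H\subset G$ that is minimal among those mapping onto $Q$. Then $H$ is an extension of $Q$ by the abelian group $H\cap N$, which is killed by $m$. The class of this extension vanishes in $H^2(K,H\cap N)$, so $\rho$ lifts to a homomorphism $\varphi:\GK_K\to H$.

The subgroup $\varphi(\GK_{Kk^s})$ of $H$ maps onto $Q$, since $\rho$ is $k$-regular. By minimality it equals $H$. Hence $H$ is regular over $k$ by Proposition \ref{standard}(i), and $G=NH$ is regular over $k$ by Proposition \ref{standard}(iii).
\end{proof}

\begin{rem}
Proposition \ref{step} relies on $\tilde C$ being cyclic: its augmentation ideal then has a single generator, whose annihilator dies in $R[\Gamma']$. For two commuting generators $t_1,t_2$, the relation $(t_2-1)(t_1-1)=(t_1-1)(t_2-1)$ survives however much their orders are enlarged. The argument therefore does not allow one to add a non-cyclic normal subgroup in a single step, and we leave \eqref{RIG} open for general $p$-groups, already in nilpotency class $4$.
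\end{rem}

\end{document}
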